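\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ep}{\epsilon}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{Recurrent entire functions that are not ergodic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the post-singular set of an entire function fills the plane, the classical dichotomy for Lebesgue-typical orbits gives no information. We show that in this case recurrence does not imply ergodicity, even if almost every orbit is dense and there is an invariant probability measure equivalent to Lebesgue measure. More generally, every invertible probability-preserving transformation is the tail factor of an entire function with such an invariant measure. All these functions carry an invariant line field.
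\end{abstract}

\section{Introduction}

An entire function $f$ splits the plane into the Fatou set, where its iterates form a normal family, and the Julia set $J(f)$. If the Fatou set is empty, the first thing one wants to know is how a randomly chosen point behaves. The basic result is due to H.~Bock \cite{bock}, and extends theorems of M.~Lyubich \cite{lyu83} and C.~McMullen \cite{mcm} on rational maps. Let $P(f)$ be the closure in the sphere of the forward orbits of all critical and asymptotic values.

\begin{thm}[Bock]\label{bock}
A non-constant meromorphic function $f$ on $\C$ has at least one of the following properties.
\begin{itemize}
\item[(i)] The Fatou set is empty, and almost every orbit of every iterate of $f$ enters any given set of positive measure infinitely often.
\item[(ii)] For almost every $z\in J(f)$, all limit points of the orbit of $z$ lie in $P(f)$.
\end{itemize}
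\end{thm}

A set $E$ is \emph{invariant} if $f^{-1}(E)=E$ up to a null set. We call $f$ \emph{ergodic} if every invariant set is null or has null complement. We call $f$ \emph{recurrent} if almost every point of every measurable set returns to that set infinitely often. An \emph{ergodic component} is an invariant set of positive measure that cannot be split into two such sets.

Alternative (i) gives both recurrence and ergodicity, while (ii) excludes recurrence unless $P(f)$ is the whole sphere. A recurrent function is therefore ergodic, except possibly when $P(f)$ is the whole sphere, and then Theorem \ref{bock} says nothing. This leaves the following question.

\begin{center}\emph{Is every recurrent entire function ergodic?}\end{center}

The examples known to us are consistent with a positive answer. The function $e^z$ is not ergodic \cite{lyu87}, but by the theorem of M.~Rees \cite{rees} and Lyubich \cite{lyu87} it is not recurrent either. J.-M.~Hemke \cite{hemke} extended their method to many other functions. Among those with finitely many singularities of the inverse, each pre-periodic or exponentially escaping, he determined the recurrent ones, and these satisfy (i). So does the recurrent exponential map with escaping singular value of W.~Cui, J.~Huang and J.~Wang \cite{chw}. The exponential maps with dense singular orbit constructed by X.~Wang and G.~Zhang \cite{wz} are ergodic as well.

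The strongest form of recurrence is the existence of an invariant probability measure equivalent to Lebesgue measure. For a rational map of degree at least two this forces ergodicity, by the work of F.~Ledrappier \cite{led}; see also \cite{dobbs}. For transcendental functions, such measures are known to exist in some meromorphic families \cite{ks} and not to exist for certain exponential maps \cite{ds}.

We show that the answer to the question is no, even under this strongest form of recurrence. In fact holomorphy puts no restriction at all on the invertible part of the dynamics. We identify $h\in L^1(\C)$ with a measure, write $f_*h$ for its image, and write $\|\cdot\|$ for total variation. An \emph{invariant line field} is a measurable function $\theta$ of modulus one with $\theta=(\theta\circ f)\overline{f'}/f'$ almost everywhere.

\begin{thm}\label{main}
Let $T$ be an invertible measure-preserving transformation of a standard probability space $(X,\mu)$. There are a transcendental entire function $f$ with $J(f)=\C$, an $f$-invariant probability measure $\nu$ equivalent to Lebesgue measure, and a measurable map $\pi:\C\to X$ such that
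\begin{itemize}
\item[(a)] $\pi\circ f=T\circ\pi$ almost everywhere, and $\pi_*\nu=\mu$;
\item[(b)] $\|f^n_*h\|\to0$ for every $h\in L^1(\C)$ with $\pi_*h=0$;
\item[(c)] $f$ has an invariant line field defined almost everywhere in $\C$.
\end{itemize}
\end{thm}

Property (b) says that $\pi$ is the only information about a point that survives for all time. Taking for $T$ the identity, we obtain the answer to our question.

\begin{thm}\label{nonerg}
For every $m\in\{2,3,\dots\}\cup\{\infty\}$ there is a recurrent entire function with exactly $m$ ergodic components, which cover $\C$ up to a null set. Each of them carries an absolutely continuous invariant probability measure with support $\C$, and almost every orbit is dense. There is also a recurrent entire function with $J(f)=\C$ that has no ergodic component.
\end{thm}

A.~Eremenko and Lyubich \cite{el} constructed an entire function with an invariant line field on a set of escaping points. In the other direction, L.~Rempe and S.~van Strien \cite{rvs} showed that a transcendental entire function has no invariant line field on its radial Julia set. Their theorem does not extend from radial to recurrent points. Recall that $f$ is \emph{exact} if every set of the form $f^{-n}(E_n)$ for all $n$ is null or has null complement.

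\begin{thm}\label{mix}
Among the entire functions that preserve a probability measure equivalent to Lebesgue measure, there is one that is exact and has an invariant line field. There is another that is ergodic but not weakly mixing.
\end{thm}

Our construction bears some resemblance to that of Rees and Hemke. There, small squares far from the origin are mapped with little distortion close to an asymptotic value, follow its orbit, and arrive still farther out. Each return takes place at a smaller scale than the one before, and the proportions lost in successive rounds are summable. Because the returns concentrate at a few points, recurrence is destroyed. We also have rounds, shrinking scales and summable losses. But we spread the returns over many tiny discs, which together reproduce the mass that was sent out. The returning points then recur, and yet remember where they came from.

Section 3 carries out one round; this is the technical Theorem \ref{step}. In Section 4 we pass to the limit and prove Theorem \ref{main}. The other two theorems are deduced in the last section.

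Building entire functions by successive approximation goes back in dynamics to \cite{el}. It was recently used in \cite{emr} to realize arbitrary dynamics on wandering sets. Our way of recycling mass is a form of cutting and stacking; compare \cite{aow}. We obtain no control over the growth or the singular set of $f$. In particular we do not decide the question for rational maps or for functions with a bounded set of singular values.

\section{Basic tools}

We write $\meas$ for Lebesgue measure, $B(z,r)$ for an open disc, and $1_E$ for an indicator function. Identities between measurable functions hold almost everywhere. For a disc $b$ we put $u_b=1_b/\meas(b)$. If $\phi$ is holomorphic and nowhere locally constant, then $\phi_*$ maps $L^1$ to $L^1$ with norm at most one. A \emph{line field} is a measurable function $\theta$ of modulus one, and $\phi^*\theta=(\theta\circ\phi)\overline{\phi'}/\phi'$.

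A polynomial of degree at least two is called \emph{escaping} if all its critical points tend to $\infty$ under iteration. Such a polynomial is hyperbolic, so almost every point tends to $\infty$; see \cite[Chapter V]{cg}.

\begin{lem}\label{cont}
Let $\phi_n$ be non-constant entire functions that converge locally uniformly on a bounded open set $W$ to a function $\phi$ that is nowhere locally constant. Then $(\phi_n)_*h\to\phi_*h$ in $L^1$ for all $h\in L^1(W)$. If $v$ is a measurable map from $\C$ to a compact metric space and $\theta$ is a line field, then $v\circ\phi_n\to v\circ\phi$ and $\phi_n^*\theta\to\phi^*\theta$ in measure on $W$.
\end{lem}

\begin{proof}
For the first claim we may assume, by linearity and density, that $h$ is continuous and supported in a disc near whose closure $\phi$ is injective. Then the inverse functions converge together with their derivatives, and the claim follows.

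By Lusin's theorem, $v$ is continuous on a compact set whose complement has small mass for $\phi_*1_W$. By the first claim this mass is also small for $(\phi_n)_*1_W$ when $n$ is large. Uniform continuity now gives $v\circ\phi_n\to v\circ\phi$ in measure. The last claim follows since $\phi_n'\to\phi'$.
\end{proof}

The next two classical facts can be found in \cite{ransford}.

\begin{thm}[Runge, Hilbert]\label{runge}
Let $K\subset\C$ be compact with connected complement. Every function holomorphic near $K$ is a uniform limit of polynomials on $K$. For every bounded open $U\supset K$ there is a polynomial $\ell$ with $|\ell|<1$ on $K$ and $|\ell|>1$ on $\C\setminus U$.
\end{thm}

We need a version of Runge's theorem that creates no attracting cycles. High powers of lemniscate polynomials were used in \cite{ly} to prescribe the shape of Julia sets, and other ways to control the critical values of approximants are given in \cite{bl}.

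\begin{lem}\label{poly}
Let $K\subset B(0,M)$ be a finite union of disjoint closed discs. Let $\phi$ be holomorphic near $K$ and non-constant on each disc. Let $V$ consist of $\phi(\partial K)$ and the values of $\phi$ at its critical points in $K$. Suppose that for each $v\in V$ there is $j\ge0$ such that $\phi^i(v)\in\operatorname{int}K$ for $i<j$ and $\phi^j(v)\notin K$.

Then $\phi$ is a uniform limit on $K$ of escaping polynomials $g$ that satisfy $|g(z)|\ge2|z|$ for $|z|\ge M+1$.
\end{lem}

\begin{proof}
Since $V$ is compact, there is $\kappa\in(0,1)$ with the following property. If $|g-\phi|\le\kappa$ on $K$, then the $g$-orbit of any point within $\kappa$ of $V$ contains a point at distance more than $\kappa$ from $K$.

Enlarge the discs of $K$ by less than $\kappa$ to disjoint closed discs with union $U$. We do this so that $\phi$ is holomorphic near $U$ and maps $U\setminus\operatorname{int}K$ to within $\kappa/3$ of $V$. Let $a$ be a polynomial very close to $\phi$ on $U$. Then the values of $a$ on $U\setminus\operatorname{int}K$, and at its critical points in $U$, are within $\kappa/2$ of $V$.

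Choose $\ell$ for $K$ and $\operatorname{int}U$ as in Theorem \ref{runge}. After multiplying $\ell$ by a constant near $1$, we find $s>0$ such that
\[Y=\{1-s\le|\ell|\le1+s\}\subset\operatorname{int}U\setminus K\]
and $\ell'$ has no zero on $Y$. Put $g_n=a+\ell^n$. Then $g_n\to a$ uniformly on $K$. For large $n$ we have $|g_n(z)|\ge2|z|+M+1$ on the set $\{|\ell|\ge1+s\}$. This set contains $\C\setminus U$, and hence $\{|z|\ge M+1\}$. So all its points escape.

Let $c$ be a critical point of $g_n$ with $|\ell(c)|<1+s$. If $c\in Y$, then
\[\ell(c)^n=-\frac{a'(c)\ell(c)}{n\ell'(c)}=O(1/n).\]
If $|\ell(c)|<1-s$, then both $\ell(c)^n$ and $a'(c)$ tend to zero uniformly, so $c$ is close to a critical point of $a$ in $U$. In both cases $g_n(c)$ is within $\kappa$ of $V$ for large $n$. Its orbit therefore leaves $U$ and escapes.
\end{proof}

The following lemma is a standard consequence of Lyapunov's convexity theorem; compare \cite{dww}.

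\begin{lem}\label{lyap}
Let $Y\subset\C$ be measurable, let $h_1,\dots,h_r\in L^1(Y)$ be non-negative, and let $\lambda$ be a probability measure on a standard Borel space. There is a measurable map $\chi$ from $Y$ to this space with $\chi_*h_j=\|h_j\|\lambda$ for all $j$.
\end{lem}

\begin{proof}
By Lyapunov's theorem, every measurable subset of $Y$ can be cut into two parts that have equal mass for each $h_j$. Repeated cutting gives a map to $\{0,1\}^{\mathbb N}$ that takes each $h_j$ to a multiple of the fair coin-tossing measure. Compose it with a Borel map that takes this measure to $\lambda$.
\end{proof}

For a probability distribution $p$ on $\Z$ put $\Var(p)=\sum_s|p_{s+1}-p_s|$.

\begin{lem}\label{smooth}
If $p$ charges two consecutive integers, then $\Var(p^{*r})\to0$ as $r\to\infty$.
\end{lem}

\begin{proof}
Write $p=a\beta+(1-a)p'$, where $0<a<1$, $p'$ is a probability distribution, and $\beta$ is uniform on the two integers. Convolution with a probability distribution does not increase $\Var$, and $\Var(\beta^{*i})=O(i^{-1/2})$. Now expand $p^{*r}$ by the binomial theorem.
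\end{proof}

\section{Recurrence}

We may embed the system of Theorem \ref{main} in the shift on $[0,1]^{\Z}$ and pass to the support of the measure. So from now on $(X,d)$ is a compact metric space of diameter at most one, $T$ is a homeomorphism, and $\mu$ has full support.

\begin{defn}
A \emph{stage} is a tuple $(g,R,\pi,\theta,\sigma)$ with the following properties.
\begin{itemize}
\item[(S1)] $g$ is an escaping polynomial, $R\ge5$, and $|g(z)|\ge2|z|$ for $|z|\ge R$. No critical orbit meets the boundary of $D=B(0,R)$. For $z\in D$ we let $\tau(z)\ge1$ be the first time at which the orbit leaves $D$.
\item[(S2)] $\pi:\C\to X$ is measurable, $\theta$ is a line field, and on $D$ we have $\pi\circ g=T\circ\pi$ and $g^*\theta=\theta$.
\item[(S3)] $\sigma\in L^1(D)$ is non-negative and non-zero, and vanishes where $\tau>n_0$, for some $n_0$. There is a probability vector $(p_1,\dots,p_{n_0})$ with $p_1,p_2>0$ and
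\[\pi_*(\sigma1_{\tau=j})=\|\sigma\|\,p_j\,\mu\qquad(1\le j\le n_0).\]
\end{itemize}
\end{defn}

As $\tau$ is finite almost everywhere, $\pi$ and $\theta$ may be prescribed freely outside $D$, and (S2) then determines them on $D$. With a stage we associate the densities
\[\rho=\sum_{j\ge0}g^j_*(\sigma1_{\tau>j}),\qquad F=\sum_{j\ge1}g^j_*(\sigma1_{\tau=j}).\]
The function $\rho$ vanishes outside $\{z\in D:\tau(z)\le n_0\}$, and
\begin{equation}\label{balance}
\rho\ge\sigma,\qquad g_*\rho=\rho-\sigma+F,\qquad\|F\|=\|\sigma\|,\qquad\pi_*\rho=\|\rho\|\mu.
\end{equation}

\begin{thm}\label{step}
Let a stage and $\ep>0$ be given. Let $H$ be a finite set of functions $h$, each bounded in modulus by a multiple of $\rho$, with $\pi_*h=0$. Then there is a stage $(\hat g,\hat R,\hat\pi,\hat\theta,\hat\sigma)$ with $\hat R\ge R+1$ such that
\begin{itemize}
\item[(a)] $|\hat g-g|<\ep$ on $\overline D$;
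\item[(b)] $\|\hat\sigma\|<\ep$, and $\hat\sigma>0$ on $\hat D$ outside a set of measure less than $\ep$;
\item[(c)] $\|\hat\rho-\rho-F\|<\ep$;
\item[(d)] $\int\big(d(\hat\pi,\pi)+|\hat\theta-\theta|\big)\rho<\ep$;
\item[(e)] $\sum_{t\ge1}\|\hat g^t_*(h1_{\hat\tau=t})\|<\ep$ for all $h\in H$.
\end{itemize}
\end{thm}

\begin{rmk}
One may think of $\sigma$ as a source, of $\rho$ as the mass that it maintains in $D$, and of $F$ as the outflow. The new polynomial feeds most of the outflow back into the source, so that a much weaker source maintains almost the same mass. We first do this with a random map, and then imitate the random map by a polynomial.
\end{rmk}

Fix $M>\max_{\overline D}|g|$, and put $\Omega=B(0,M)$ and $A=\Omega\setminus\overline D$. Let $0<\eta<1$ and $\delta>0$. Let $\CC$ be a finite partition of $X$ into Borel sets of positive measure and diameter less than $\delta$. Choose disjoint closed discs $B_C$, $C\in\CC$, in the annulus $\{M+2<|z|<2M+2\}$, and let $B$ be their union. The values of $\pi$ and $\theta$ outside $\Omega$ play no role in the stage. So we may assume that $\pi\in C$ and $\theta=1$ on $B_C$. Define
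\[A_C=\{z\in A:T\pi(z)\in C\},\qquad\sigma_C=\frac{\sigma1_{\pi\in C}}{\|\sigma\|\mu(C)},\qquad w_C=(1-\eta)\sigma_C+\eta\,u_{B_C}.\]
Each $w_C$ is a probability density carried by $\{\pi\in C\}$. The random map is described by the operator
\[\LL h=g_*(h1_D)+\sum_{C\in\CC}\Big(\int_{A_C}h\Big)w_C.\]
It is positive, moves the mass in $\Omega$ to $\Omega\cup B$ without loss, and discards the mass outside $\Omega$.

A loop from the source through $A$ takes $j+1$ steps with probability $p_j$. Accordingly we put
\[\tilde p_{j+1}=p_j,\qquad q=\sum_{r\ge0}\eta(1-\eta)^r\,\tilde p^{*r},\qquad\tilde q=\tilde p*q.\]
These distributions do not depend on $\CC$, and they have finite mean. By Lemma \ref{smooth}, $\Var(q)\to0$ as $\eta\to0$.

\begin{lem}\label{model}
The operator $\LL$ has the following properties.
\begin{itemize}
\item[(i)] If $h\ge0$ vanishes outside $\{z\in D:\tau(z)\le n_0\}$, then
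\[\sum_{t\le N}\|1_B\LL^th\|\ge\big(1-(1-\eta)^{\lfloor N/(n_0+1)\rfloor}\big)\|h\|.\]
\item[(ii)] $\sum_{t\ge0}1_\Omega\LL^t(\eta\sigma)=\rho+F$ and $\int_{B_C}\LL^t\sigma=\|\sigma\|\,\tilde q_t\,\mu(C)$. In particular $\|\rho+F\|=\eta\|\sigma\|\sum_tt\,\tilde q_t$.
\item[(iii)] For $h\in H$ and fixed $\eta$ and $N$,
\[\limsup_{\delta\to0}\sum_{t\le N}\|1_B\LL^th\|\le n_0\Var(q)\|h\|.\]
\end{itemize}
\end{lem}

\begin{proof}
The mass that remains in $\Omega$ passes through $A$ at least once in any $n_0+1$ consecutive steps. Each passage sends the fraction $\eta$ to $B$. This gives (i).

Let $T_*\alpha=\alpha\circ T^{-1}$, and let $E$ be the conditional expectation on $L^1(\mu)$ with respect to $\CC$. Suppose that $h$ is bounded by a multiple of $\rho$, and let $\alpha_j\in L^1(\mu)$ be the density of $\pi_*(h1_{\tau=j})$. By (S2),
\[\LL^{j+1}(h1_{\tau=j})=\sum_C\Big(\int_CT_*^{j+1}\alpha_j\,d\mu\Big)w_C.\]
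For any $\alpha\in L^1(\mu)$ we have $\sum_C(\int_C\alpha\,d\mu)\sigma_C=(E\alpha\circ\pi)\,\sigma/\|\sigma\|$. By (S3), the part of this density on $\{\tau=i\}$ is mapped by $\pi$ to $p_i(E\alpha)\mu$. Induction on the number of loops therefore gives
\begin{equation}\label{exit}
1_B\LL^th=\sum_C\Big(\int_C\beta_t\,d\mu\Big)u_{B_C},
\end{equation}
where
\[\beta_t=\sum\eta(1-\eta)^rp_{j_1}\cdots p_{j_r}\;T_*^{j_r+1}E\cdots T_*^{j_1+1}E\,T_*^{j+1}\alpha_j.\]
The sum runs over all $r\ge0$ and $j,j_1,\dots,j_r$ with $(j+1)+(j_1+1)+\dots+(j_r+1)=t$.

For $h=\sigma$ the functions $\alpha_j=\|\sigma\|p_j$ are constant, so $\beta_t=\|\sigma\|\tilde q_t$. Moreover, each loop returns the density $(1-\eta)\sigma$ and contributes $\rho+F$ to the total mass seen in $\Omega$. Since $\sum_r\eta(1-\eta)^r=1$, this proves (ii).

As $\delta\to0$, the operator $E$ tends strongly to the identity. Hence $\beta_t\to T_*^t\sum_jq_{t-j-1}\alpha_j$ in $L^1(\mu)$. For $h\in H$ we have $\sum_j\alpha_j=0$, so
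\[\sum_t\Big\|\sum_jq_{t-j-1}\alpha_j\Big\|\le\sum_j\|\alpha_j\|\sum_t|q_{t-j-1}-q_{t-1}|\le n_0\Var(q)\|h\|.\]
Together with (\ref{exit}) this gives (iii).
\end{proof}

\begin{lem}\label{real}
There are escaping polynomials $g_n$ and sets $Z_n\subset\Omega$ with $\meas(Z_n)\to0$ such that
\begin{itemize}
\item[(i)] $g_n\to g$ uniformly on $\overline D$, and $|g_n(z)|\ge2|z|$ for $|z|\ge M+1$;
\item[(ii)] $(g_n)_*(h1_\Omega)\to\LL h$ for every $h\in L^1$;
\item[(iii)] $d(\pi\circ g_n,T\circ\pi)<2\delta$ and $|g_n^*\theta-\theta|<2\delta$ on $\Omega\setminus Z_n$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\gamma>0$ and finitely many continuous functions $h$ on $\overline\Omega$ be given. It suffices to find one polynomial for which the errors in (i) and (ii), and the measure of the exceptional set in (iii), are $O(\gamma)$. The implied constants may depend on these functions and on $M$ and $\CC$.

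\emph{The targets.} Call a closed disc $b$ a \emph{target for $C$} if it has two properties. First, either $b\subset B_C$, or there is $j\ge1$ such that $g^i(b)\subset D$ for $0\le i<j$ and $g^j(b)\cap\overline D=\emptyset$. Second, there is a constant $\theta_b$ of modulus one such that $\pi\in C$ and $|\theta-\theta_b|<\delta/2$ on all but the fraction $\gamma$ of $b$.

By Lebesgue's differentiation theorem, almost every point at which $w_C>0$ is the centre of arbitrarily small targets for $C$ on which $w_C$ is almost constant in the mean. Vitali's covering theorem then gives finitely many targets for $C$ and a convex combination with
\[\Big\|w_C-\sum_b\lambda_{C,b}\,u_b\Big\|<\gamma.\]
Let $\Lambda$ consist of the curve $g(\partial D)$, the curves $g^j(\partial b)$ for the chosen targets in $D$, and the first point outside $\overline D$ on each critical orbit of $g$. This is a compact null set disjoint from $\overline D$.

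\emph{The pieces.} Take a grid of squares so fine that each $h$ oscillates by less than $\gamma$ on each square. Use the same two theorems to find finitely many disjoint closed discs $Q\subset A\setminus\Lambda$, each inside one square, that cover $A$ up to measure $\gamma$. We choose them so that each $Q$ has a cell $C(Q)$ and a constant $\theta_Q$ of modulus one with $T\pi\in C(Q)$ and $|\theta-\theta_Q|<\delta/2$ on all but the fraction $\gamma$ of $Q$.

These discs may be as small as we please. So we can assign to each $Q$ a target $b(Q)$ for $C(Q)$ in the following way. In each square, the total area of the discs with $C(Q)=C$ is divided among the targets in the proportions $\lambda_{C,b}$, and the sum of all errors is less than $\gamma$.

Let $K$ be the union of $\overline D$ and the discs $Q$. Put $\phi=g$ near $\overline D$. Near $Q$, let $\phi$ be an affine map that takes $Q$ onto $b(Q)$ and satisfies $\theta_{b(Q)}\overline{\phi'}/\phi'=\theta_Q$.

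\emph{The estimates.} The union of the discs with $C(Q)=C$ differs from $A_C$ by a set of measure $O(\gamma)$. Also $\phi_*1_Q=\meas(Q)\,u_{b(Q)}$. Therefore
\[\|\phi_*(h1_K)-\LL h\|=O(\gamma).\]
On all but the fraction $2\gamma$ of $Q$, the points $\pi\circ\phi$ and $T\circ\pi$ lie in the same cell, and $|\phi^*\theta-\theta|<\delta$. On $D$ we have (S2).

The set $V$ of Lemma \ref{poly} consists of $g(\partial D)$, critical values of $g$, and boundaries of targets. The orbit of each of its points stays in $D$ until it lands in $\Lambda\cup B$, which is disjoint from $K$. So $\phi$ is a uniform limit on $K$ of escaping polynomials with the growth required in (i). Lemma \ref{cont}, applied on $\operatorname{int}K$, transfers the estimates to these polynomials. Since $\meas(\Omega\setminus K)\le\gamma$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
Let $\ep_1>0$ be small compared with $\ep/(1+\|\rho\|)$. We choose $\eta$, $N$, $\CC$ and $n$ in this order.

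Choose $\eta$ with $\eta\|\sigma\|<\ep_1$ and $n_0\Var(q)\|h\|<\ep_1$ for all $h\in H$. Choose $N\ge2$ with
\[(1-\eta)^{\lfloor N/(n_0+1)\rfloor}\|h\|<\ep_1\quad(h\in H\cup\{\rho\}),\qquad\eta\|\sigma\|\sum_{t>N}t\,\tilde q_t<\ep_1.\]
Next choose $\delta<\ep_1/(2N)$ and $\CC$ such that
\begin{equation}\label{cancel}
\sum_{t\le N}\|1_B\LL^th\|<2\ep_1\qquad(h\in H),
\end{equation}
which is possible by Lemma \ref{model}(iii). By uniform continuity we may also require that, for $t\le N$,
\begin{equation}\label{shadow}
d(x_{i+1},Tx_i)<2\delta\ \ (0\le i<t),\quad d(y,x_t)<\delta\quad\Longrightarrow\quad d(T^{-t}y,x_0)<\ep_1.
\end{equation}
Let $\hat g=g_n$ be given by Lemma \ref{real}, with $n$ large. Choose $\hat R\in(M+1,M+2)$ so that the circle $|z|=\hat R$ misses the critical orbits of $\hat g$. Then (S1) and (a) hold.

\emph{Good orbits.} Let $G_t$ be the set of points whose $\hat g$-orbit lies in $\Omega\setminus Z_n$ at times $0,\dots,t-1$ and in $B$ at time $t$. Put $G=G_1\cup\dots\cup G_N$. On $G_t$ we have $\hat\tau=t$. The operators $\LL_nh=(g_n)_*(h1_{\Omega\setminus Z_n})$ have norm at most one and converge strongly to $\LL$. Hence, for each $t\ge1$ and $h\in L^1$,
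\begin{equation}\label{good}
\hat g^t_*(h1_{G_t})=1_B\LL_n^th\longrightarrow1_B\LL^th\qquad(n\to\infty).
\end{equation}
By Lemma \ref{model}(i), for large $n$,
\begin{equation}\label{bad}
\int_{\C\setminus G}|h|<\ep_1\qquad(h\in H\cup\{\rho\}).
\end{equation}
Now (\ref{cancel}), (\ref{good}) and (\ref{bad}) give (e).

\emph{The new source.} Partition $\C\setminus\hat D$ into measurable sets $Y_C\supset B_C$, and put
\[W_{t,C}=\{z\in\hat D:\hat\tau(z)=t,\ \hat g^t(z)\in Y_C\}.\]
All preimages of $B(0,2\hat R)$ lie in $\hat D$. So $W_{t,C}$ contains $\hat g^{-t}(B_C)$ and has positive measure.

For $t\le N$ let $m_{t,C}$ be the integral of $\eta\sigma$ over $G_t\cap W_{t,C}$, and let $m_t=\min_Cm_{t,C}/\mu(C)$. For $t>N$ put $m_t=0$. By (\ref{good}) and Lemma \ref{model}(ii), $m_t\to\eta\|\sigma\|\tilde q_t$ for $t\le N$. Multiply $\eta\sigma1_G$ on each $W_{t,C}$ by a constant in $[0,1]$ to obtain a function $\sigma^\circ$ with
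\[\int_{W_{t,C}}\sigma^\circ=m_t\,\mu(C).\]
The density $\rho^\circ=\sum_i\hat g^i_*(\sigma^\circ1_{\hat\tau>i})$ satisfies
\[\rho^\circ\le\sum_{i<N}1_\Omega\LL_n^i(\eta\sigma)\longrightarrow\sum_{i<N}1_\Omega\LL^i(\eta\sigma)\le\rho+F.\]
For large $n$ its norm $\sum_tt\,m_t$ exceeds $\|\rho+F\|-\ep_1$. Hence $\|\rho^\circ-\rho-F\|<2\ep_1$ for large $n$. We now fix $n$.

Choose $\hat n_0\ge N$ with $\meas\{z\in\hat D:\hat\tau(z)>\hat n_0\}<\ep$, and put
\[\hat\sigma=\sigma^\circ+s\sum_{t\le\hat n_0}\sum_C\frac{\mu(C)}{\meas(W_{t,C})}\,1_{W_{t,C}}.\]
For small $s>0$ we obtain (b) and (c). Moreover $\int_{W_{t,C}}\hat\sigma=(m_t+s)\mu(C)$ for $t\le\hat n_0$.

\emph{The maps $\hat\pi$ and $\hat\theta$.} By Lemma \ref{lyap} there is a map $\hat\pi:Y_C\to C$ that takes the restriction of $\hat g^t_*(\hat\sigma1_{\hat\tau=t})$ to $Y_C$ to the measure $(m_t+s)\mu|_C$, for all $t\le\hat n_0$ at once. Put $\hat\theta=1$ outside $\hat D$, and extend $\hat\pi$ and $\hat\theta$ to $\hat D$ by (S2). Since $\mu$ is $T$-invariant,
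\[\hat\pi_*(\hat\sigma1_{\hat\tau=t})=(m_t+s)\mu\qquad(t\le\hat n_0).\]
So (S3) holds.

Finally let $z\in G_t$ with $t\le N$. Apply (\ref{shadow}) to $x_i=\pi(\hat g^i(z))$ and $y=\hat\pi(\hat g^t(z))$, noting that $y$ and $x_t$ lie in the same cell. This gives $d(\hat\pi(z),\pi(z))<\ep_1$. Since $\hat\theta=\theta$ on $B$, adding the errors of Lemma \ref{real}(iii) along the orbit gives $|\hat\theta(z)-\theta(z)|<2N\delta<\ep_1$. Together with (\ref{bad}) this proves (d).
\end{proof}

\section{Entire functions}

We now iterate Theorem \ref{step}.

\begin{proof}[Proof of Theorem \ref{main}]
For the first stage take $g_1(z)=z^2+4$, $R_1=5$ and $\sigma_1=1_{\tau\le2}$. Outside $D_1$ put $\theta_1=1$, and choose $\pi_1$ by Lemma \ref{lyap} so that (S3) holds. Fix a sequence $(\psi_i)$ that is uniformly dense in the real continuous functions on $\C$ with compact support.

Suppose that stage $k$ has been constructed. For $i\le k$ define $v_{ik}\in L^\infty(\mu)$ by $(\pi_k)_*(\psi_i\rho_k)=v_{ik}\cdot(\pi_k)_*\rho_k$. Let $H_k$ consist of the functions
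\[h_{ik}=(\psi_i-v_{ik}\circ\pi_k)\rho_k,\qquad i\le k.\]
They satisfy $(\pi_k)_*h_{ik}=0$. Choose Lipschitz functions $\tilde v_{ik}$ on $X$, bounded by $\sup|\psi_i|$ and within $2^{-k}$ of $v_{ik}$ in $L^1(\mu)$.

We obtain stage $k+1$ from Theorem \ref{step}, applied with $H_k$ and a number $\ep_k\le\ep_{k-1}/2$, where $\ep_0=1$. We take $\ep_k$ so small that the following conditions hold.
\begin{itemize}
\item[(1)] Every entire $f$ with $|f-g_k|\le2\ep_k$ on $\overline{D_k}$ is not affine and satisfies
\[\|f_*\rho_k-(g_k)_*\rho_k\|+\int\big(d(\pi_k\circ f,T\circ\pi_k)+|f^*\theta_k-\theta_k|\big)\rho_k<2^{-k}.\]
\item[(2)] If $k\ge2$, every such $f$ satisfies $\lim_n\|f^n_*h\|<2\ep_{k-1}$ for all $h\in H_{k-1}$.
\item[(3)] Every subset of $\{\rho_k>0\}$ of $\rho_k$-mass at most $2\ep_k$ has measure less than $2^{-k}$.
\item[(4)] The Lipschitz constants of the $\tilde v_{ik}$, $i\le k$, are less than $2^{-k}/\ep_k$.
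\end{itemize}
Condition (1) can be met by Lemma \ref{cont}. For (2), note that $\|f^n_*h\|$ is non-increasing in $n$, and that for every $N$
\[\lim_n\|f^n_*h\|\le\sum_{t\le N}\|f^t_*(h1_{\tau_k=t})\|+\|h1_{\tau_k>N}\|.\]
Choose $N$ so that the last term is less than $\ep_{k-1}/2$. Then use Theorem \ref{step}(e) and apply Lemma \ref{cont} to $f^t$ on the open set of points whose $g_k$-orbit stays in $D_k$ up to time $t-1$.

\emph{Convergence.} The polynomials $g_k$ converge locally uniformly to an entire function $f$ with $|f-g_k|\le2\ep_k$ on $\overline{D_k}$. So (1) and (2) apply to $f$. Since $\|\rho_{k+1}-\rho_k\|\le\ep_k+\ep_{k-1}$ for $k\ge2$, the densities $\rho_k$ converge in $L^1$ to some $\rho$.

Put $\rho_k^-=\inf_{j\ge k}\rho_j$, so that $\rho_k^-\le\rho$. As $F_j\ge0$, Theorem \ref{step}(c) gives $\|\rho_k-\rho_k^-\|\le2\ep_k$. By (3) and Theorem \ref{step}(b), for $k\ge2$ we have $\rho_k^->0$ on $D_k$ outside a set of measure at most $2^{-k}+\ep_{k-1}$. The increasing sets $\{\rho_k^->0\}$ therefore exhaust $\C$ up to a null set. In particular $\rho>0$ almost everywhere. By Theorem \ref{step}(d),
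\[\int\sum_{j\ge k}\big(d(\pi_{j+1},\pi_j)+|\theta_{j+1}-\theta_j|\big)\rho_k^-\le2\ep_k.\]
So $\pi_k$ and $\theta_k$ converge almost everywhere to a map $\pi$ and a line field $\theta$, and
\begin{equation}\label{close}
\int d(\pi,\pi_k)\,\rho_k\le4\ep_k.
\end{equation}

\emph{Invariance.} By (\ref{balance}) and (1), $\|f_*\rho_k-\rho_k\|\le2^{-k}+2\|\sigma_k\|\to0$. Hence $\nu=\rho/\|\rho\|$ is an invariant probability measure equivalent to Lebesgue measure. The last identity in (\ref{balance}) passes to the limit and gives $\pi_*\nu=\mu$.

By the invariance of $\nu$ we have $\pi_k\circ f\to\pi\circ f$ and $f^*\theta_k\to f^*\theta$ in $\nu$-measure. So (1) yields $\pi\circ f=T\circ\pi$ and $f^*\theta=\theta$. This proves (a) and (c).

\emph{Proof of (b).} Consider the seminorm $\|h\|_f=\lim_n\|f^n_*h\|$ on $L^1$. Because $\pi_*f^n_*h=T^n_*\pi_*h$ and $T$ is invertible,
\[\|\pi_*h\|\le\|h\|_f\le\|h\|.\]
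Fix $i$ and let $k\to\infty$. By (2), $\|h_{ik}\|_f\to0$. By (4), (\ref{close}) and the choice of $\tilde v_{ik}$,
\[\|h_{ik}-(\psi_i-\tilde v_{ik}\circ\pi)\rho\|\to0.\]
The functions $\psi_i\rho$ are dense in the real space $L^1$. So for every real $h\in L^1$ and $\ep>0$ there is a continuous $v$ on $X$ with $\|h-(v\circ\pi)\rho\|_f<\ep$. If $\pi_*h=0$, then
\[\|(v\circ\pi)\rho\|=\|\pi_*((v\circ\pi)\rho)\|=\|\pi_*(h-(v\circ\pi)\rho)\|<\ep,\]
and hence $\|h\|_f<2\ep$. Thus $\|h\|_f=0$. For complex $h$, treat the real and imaginary parts separately.

\emph{The Julia set.} By Poincar\'e's theorem $f$ is recurrent. A Fatou component would therefore be periodic, with almost all of its points recurrent. By the classification of periodic components \cite{berg}, it would be a Siegel disc. Let $W$ be the union of its cycle. Then $f$ is injective on $W$, and $f(W)\subset W$. As $\nu(f^{-1}(W))=\nu(W)$, the set $f^{-1}(W)\setminus W$ is null. So almost every point of $W$ has only one preimage, which is impossible since $f$ is not affine. Hence $J(f)=\C$, and in particular $f$ is transcendental.
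\end{proof}

\section{Other applications}

Theorem \ref{main}(b) transfers the ergodic properties of $T$ to $f$. The argument is the usual one for tail $\sigma$-algebras; compare \cite{lin}. For $h\in L^1(\nu)$ let $\bar h\in L^1(\mu)$ be its conditional expectation with respect to $\pi$.

\begin{lem}\label{tail}
Let $f$ be as in Theorem \ref{main}. A set has the form $f^{-n}(E_n)$ for every $n$ if and only if it has the form $\pi^{-1}(E')$, both up to null sets. The invariant sets of $f$ are the preimages of the invariant sets of $T$. Moreover, for $u\in L^\infty(\nu)$ and $h\in L^1(\nu)$,
\[\int(u\circ f^n)\,h\,d\nu-\int(\bar u\circ T^n)\,\bar h\,d\mu\to0.\]
\end{lem}

\begin{proof}
Suppose that $E=f^{-n}(E_n)$ for all $n$. If $\bar h=0$, then
\[\Big|\int_Eh\,d\nu\Big|\le\|f^n_*(h\nu)\|\to0.\]
So $1_E$ is a function of $\pi$. Conversely $\pi^{-1}(E')=f^{-n}(\pi^{-1}(T^nE'))$. The claim on invariant sets follows from this and from Theorem \ref{main}(a).

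For the last claim, (b) allows us to replace $h$ by $\bar h\circ\pi=\bar h\circ T^{-n}\circ\pi\circ f^n$. The two integrals are then equal, by the invariance of $\nu$ and $\mu$.
\end{proof}

Thus $f$ is ergodic, weakly mixing or mixing exactly when $T$ is.

\begin{proof}[Proof of Theorem \ref{nonerg}]
Let $X$ consist of $m$ points of positive mass, and let $T$ be the identity. The function $f$ of Theorem \ref{main} is recurrent. By Lemma \ref{tail}, its ergodic components are the sets $E_x=\pi^{-1}(x)$, and each carries the invariant probability measure $\nu_x=\nu|_{E_x}/\nu(E_x)$.

Let $W$ be a non-empty open set. Since $J(f)=\C$, the sets $f^n(W)$ cover the plane with at most one exception. So one of them meets $E_x$ in positive measure, and by invariance so does $W$. Hence $\nu_x$ has support $\C$. By the ergodic theorem almost every orbit in $E_x$ is equidistributed with respect to $\nu_x$, and therefore dense.

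For the last statement, take the identity on $[0,1]$ with Lebesgue measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mix}]
If $X$ is a single point, then $f$ is exact by Lemma \ref{tail}, and it has an invariant line field by Theorem \ref{main}(c). If $T$ is an irrational rotation of the unit circle, then $f$ is ergodic and $\pi$ is a non-constant eigenfunction.
\end{proof}

\begin{rmk}
The functions of Theorem \ref{nonerg} violate alternative (i) of Theorem \ref{bock}. They therefore satisfy (ii), and recurrence forces $P(f)$ to be the whole sphere. So they lie exactly in the case that Bock's theorem leaves undecided.
\end{rmk}

\end{document}
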